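\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathsf{E}}
\renewcommand{\Pr}{\mathsf{P}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rI}{\mathrm{I}}
\newcommand{\rD}{\mathrm{D}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\DTC}{\mathrm{DTC}}
\newcommand{\hel}{\operatorname{hel}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\eps}{\varepsilon}
\newcommand{\spn}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\par\medskip\noindent\emph{Step #1.}\quad}

\title{Entropy gaps and mixtures of linear codes}
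\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider random variables indexed by the projective plane over $\F_q$. If non-collinear triples are independent, and any two variables on a line determine the others on that line, then up to relabelling they are the values of a uniformly random linear map. The failure of these conditions is measured by the gap $\Gamma$ in a Shannon inequality built from total correlation and dual total correlation.

We prove that this characterization is stable with a linear loss. Up to a constant depending only on $q$, the gap $\Gamma$ equals the entropic distance from a low-information mixture of linear codes. The alphabets are arbitrary finite sets, and the vector spaces are constructed from the entropies alone.

As a consequence, a partial Steiner system with a $1/K$ fraction of the maximum possible number of subplanes has a $K^{-O(1)}$-dense part that embeds exactly into a projective space of comparable size.
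\end{abstract}

\section{Introduction}

Let $X_1,\dots,X_n$ be finite-valued random variables. Their total correlation (`TC') and dual total correlation (`DTC') are
\[\TC=\sum_i\rH(X_i)-\rH(X_1,\dots,X_n),\qquad \DTC=\rH(X_1,\dots,X_n)-\sum_i\rH\big(X_i\,\big|\,(X_j)_{j\ne i}\big).\]
Each is the gap in an entropy inequality, and each vanishes only for product measures. Austin~\cite{Aus} proved a stability theorem for the second: a distribution with $\DTC=o(n)$ is a low-information mixture of near-product measures. He asked whether other gaps are stable in a similar sense, and singled out the problem of finding one that detects a structure other than independence~\cite[Subsection 9.3]{Aus}. This paper gives such a gap. The structure it detects is linear algebra over a finite field.

Fix the field $\F=\F_q$. For an $\F$-vector space $E$, let $\PP(E)$ consist of one non-zero vector from each one-dimensional subspace. Let $X=(X_v)$ be finite-valued random variables indexed by the plane $\PP(\F^3)$. When $q=2$ there are just seven of them, indexed by the Fano plane. With $T$ ranging over triples of distinct points, define
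\begin{equation}\label{eq:gap}
\Gamma(X):=\sum_{T\ \mathrm{collinear}}\big[\rH(X_T)-\DTC(X_T)\big]+\sum_{T\ \text{non-collinear}}\TC(X_T).
\end{equation}
Each bracket is a sum of three terms of the form $\rH(X_w\,|\,X_u,X_v)$. Thus $\Gamma\ge0$ is a Shannon inequality.

If $V$ is a finite vector space and $\Lambda:\F^3\to V$ is a uniformly random linear map, then the variables $X_v=\Lambda(v)$ have $\Gamma=0$. Their joint distribution is uniform on a linear code. Up to relabelling there are no other cases of equality (Proposition~\ref{prop:exact}). Our main result describes all the distributions for which $\Gamma$ is small. We measure closeness by the conditional Rokhlin distance
\[\rho(Y,Y'\,|\,\Theta):=\rH(Y\,|\,Y',\Theta)+\rH(Y'\,|\,Y,\Theta).\]

\paragraph{Theorem A.}
\emph{There is a constant $C$, depending only on $q$, for which the following holds. Any finite-valued family $X=(X_v)_{v\in\PP(\F^3)}$ can be coupled with a finite-valued random variable $\Theta$ and a random linear map $\Lambda:\F^3\to V_\Theta$, where each $V_\theta$ is a finite $\F$-vector space, so that}
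\begin{enumerate}
\item[(a)] \emph{the mutual information in the mixture satisfies $\rI(\Theta\,;X)\le C\,\Gamma(X)$,}
\item[(b)] \emph{$\rho(X_v,\Lambda(v)\,|\,\Theta)\le C\,\Gamma(X)$ for every $v$, and}
\item[(c)] \emph{$3\,\E\log|V_\Theta|-\rH(\Lambda\,|\,\Theta)\le C\,\Gamma(X)$.}
\end{enumerate}
\emph{Conversely, if in some coupling all of these left-hand sides are at most $k$, then $\Gamma(X)\le Ck$.}

\medskip

The left-hand side of (c) is the average Kullback--Leibler divergence of $\Lambda$ from a uniformly random linear map. A mixture is needed: if a fair coin decides whether $X$ is constant or is a uniformly random linear map into a huge space, then $\Gamma=O(1)$, but no single space $V$ can serve.

The bounds do not depend on the alphabets or on the entropies $\rH(X_v)$, and they hold for all values of $\Gamma$. In particular, they cover the range $\Gamma=o(\rH(X))$ that arises in coding problems. Any sequence of distributions whose normalized entropy vectors approach the rank function of the plane is asymptotically linear, in the sense of (a)--(c). By the converse, the linear dependence on $\Gamma$ is optimal.

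Theorem A has a purely combinatorial consequence. A \textbf{partial Steiner system} consists of $N$ points and some blocks of size $q+1$, with any two points lying in at most one block. A \textbf{subplane} is a collection of points and blocks isomorphic to $\PP(\F^3)$ with its lines. Three non-collinear points determine a subplane, so there are at most $N^3$ subplanes.

\paragraph{Theorem B.}
\emph{There is a constant $C$, depending only on $q$, for which the following holds. Let $K\ge2$, and suppose that a partial Steiner system on $N$ points has at least $N^3/K$ subplanes. Then one can choose at least $N^3/K^C$ of those subplanes, and a single injection from the union of their points into a projective space over $\F$ with at most $K^CN$ points, so that each of their blocks is mapped onto a line.}

\medskip

Part I develops operations that enlarge an approximately linear configuration, at the price of multiplying its error by a constant. Part II shows that in a projective space of large dimension the error can be divided by any prescribed constant. The gain comes from a concave function on $\{0,1,\dots,M\}$. The obvious bound on this function is $O(M^2)$, which says nothing useful about its second differences. But any change of basis in $\F^M$ can be computed in $O(M^2/\log M)$ steps, and this saving forces some second differences to be $o(1)$. Alternating the two procedures makes the error tend to zero geometrically, and the total distance moved is $O(\Gamma)$.

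\subsection*{Relation to previous work}

Distributions whose entropies are exactly proportional to the rank function of a matroid were studied by Simonis and Ashikhmin~\cite{SimAsh} and by Mat\'u\v{s}~\cite{Mat}, who showed how groups can be recovered from them. The case $\Gamma=0$ of Theorem A belongs to that theory. Its counterpart in model theory is the group configuration theorem; see~\cite{EvaHru} for an application to projective planes.

For approximate equality, the main known tools are the conditionally independent copies of Zhang and Yeung~\cite{ZhaYeu} and the extraction of common information~\cite{MMRV}. Yashfe~\cite{Yas} combined them to prove a Desargues theorem for limits of entropy functions, and our Lemma~\ref{lem:raise} is an argument of the same kind. Such arguments give new incidences, but each use increases the error. I do not know of an earlier result that passes from approximate entropy identities on unstructured alphabets to an exact linear code, with bounds independent of the alphabets.

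Extraction of common information is usually carried out with logarithmic losses. We need it with a purely linear loss, and prove this as Proposition~\ref{prop:extract}. A statement of that type was conjectured by Wentworth and Lorell in their work on `natural latents'~\cite{WenLor}. It is only a tool here, and I make no claim of priority for it. We also borrow from~\cite{Aus} the method of removing dependence by conditioning on a well-chosen set of coordinates.

\subsection*{Relation to approximate algebraic structure}

Gowers and Long~\cite{GowLon} studied a question attributed to Hrushovski: if a cancellative binary operation is associative on a positive proportion of triples, must it come from a group? They proved that a dense part of it approximates the multiplication of a \emph{metric} group, to any prescribed accuracy. Green~\cite{Gre} showed that one cannot ask for exact agreement with a group, the obstruction being rounded multiplication on a net in $\mathrm{SO}(3)$. Theorem B has a stronger hypothesis, which also encodes commutativity and the characteristic. Under that hypothesis the obstruction disappears. We obtain exact agreement, with a finite group of comparable size, and with polynomial bounds.

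Theorem A may also be compared with the polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao~\cite{GGMT}, and with the recent stability theorem for matrix-valued functions of Green and Peluse~\cite{GrePel}. In those results the vector spaces are given, and one looks for a subspace or a linear map. Here the problem is to produce the addition law itself. We use neither theorem, but the plan of reducing a defect while moving a comparable distance follows~\cite{GGMT}. Conditioning on linear forms in independent variables is familiar from that paper and from polar codes~\cite{Ari}. The circuit bound is Lupanov's~\cite{Lup}. Step 3 of Proposition~\ref{prop:improve} is an entropic relative of the treatment of systems of complexity one in~\cite{HosKra,GreTao}.

\bigskip
\noindent{\bf\large Part I: Some basic theory of approximately linear arrays}

\section{Background from information theory}

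Logarithms are natural, and random variables are finite-valued unless we say otherwise. Implied constants depend only on $q$ and on any subscripts shown. We enlarge the probability space freely. To \textbf{glue} joint distributions along a common marginal is to couple them conditionally independently over it.

We use these consequences of the chain rule:
\begin{align}
\rH(W\,|\,P)&\le\rH(W\,|\,P,P_1)+\rH(W\,|\,P,P_2)+\rI(P_1\,;P_2\,|\,P),\label{eq:two}\\
\rI(X\,;Y\,|\,W)&=\rI(X\,;Y)-\rH(W)+\rH(W\,|\,X)+\rH(W\,|\,Y)-\rH(W\,|\,X,Y),\label{eq:id}\\
\TC(W_1;\dots;W_n)&\le\TC(P_1;\dots;P_n)+\textstyle\sum_i\rH(W_i\,|\,P_i).\label{eq:mono}
\end{align}
The last is proved in~\cite[Subsection 4.3]{Aus}.

The Hellinger metric is given by $\hel^2(\mu,\nu):=\sum_x(\sqrt{\mu(x)}-\sqrt{\nu(x)})^2$. This square is jointly convex, decreases on taking marginals, and is at most $\min\{2,\rD(\mu\|\nu)\}$. Also $\frac12\hel^2\le\frac12\|\mu-\nu\|_1\le\hel$. Since $\nu\le2\mu+2(\sqrt\mu-\sqrt\nu)^2$ pointwise,
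\begin{equation}\label{eq:change}
\int f\,\mathrm d\nu\le2\int f\,\mathrm d\mu+4\hel^2(\mu,\nu)\qquad\hbox{whenever }0\le f\le2.
\end{equation}

\begin{lem}\label{lem:llr}
Let $\mu\ll\nu$ and $\ell:=\log(\mu/\nu)$. Under $\mu$, both $\Pr(\ell>1)$ and $\E[\ell\,;\,\ell\le3]$ are at most $O(\hel^2(\mu,\nu))$, and $\E[|\ell|\,;\,|\ell|>1/3]=O(\rD(\mu\|\nu))$.
\end{lem}

\begin{proof}
Put $s:=1-\mathrm e^{-\ell/2}$. Then $\E s^2\le\hel^2$ and $\E s=\frac12\hel^2$. The first bound follows from Markov's inequality. The second follows because $\ell\le2s+O(s^2)$ when $\ell\le3$, and $s>0$ otherwise. For the third, $\ell-1+\mathrm e^{-\ell}$ is non-negative, has mean at most $\rD(\mu\|\nu)$, and is at least a constant multiple of $|\ell|$ when $|\ell|>1/3$.
\end{proof}

\section{Triples with common information}

For three random variables, let
\[\delta:=\rI(X\,;Y\,|\,Z)+\rI(X\,;Z\,|\,Y)+\rI(Y\,;Z\,|\,X)=2\,\DTC-\TC.\]
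This is the gap in the inequality $\TC\le(n-1)\DTC$ of~\cite[Subsection 4.4]{Aus} when $n=3$.

\begin{prop}\label{prop:extract}
There is a function $W$ of $(X,Y,Z)$ such that
\[\rH(W\,|\,X)+\rH(W\,|\,Y)+|\rH(W)-\rI(X\,;Y)|=O(\delta).\]
The same holds with every quantity conditioned on a further random variable, on which $W$ may then depend.
\end{prop}

\begin{proof}
The conditional version follows by averaging. Let $\kappa$ be the minimum of $\rH(W|X)+\rH(W|Y)+\rI(X;Y|W)$ over functions $W$ of the triple. By~\eqref{eq:id}, it suffices to prove that $\kappa=O(\delta)$.

We twice use the following reduction. Let $U$ be a function of the triple whose entropy given any two of $X,Y,Z$ is at most $\eta$. Write $\delta_U$ and $\kappa_U$ for the values of $\delta$ and $\kappa$ in the conditional distribution given $U$. Then~\eqref{eq:two} and the chain rule give
\begin{equation}\label{eq:split}
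\rH(U|X),\ \rH(U|Y)\le2\eta+\delta,\qquad\E\delta_U\le\delta+3\eta,\qquad\kappa\le4\eta+2\delta+\E\kappa_U.
\end{equation}

\step{1}We show that $\kappa=O(1+\delta)$, by the sampling method of~\cite{LiElG,LiAna}. Let $\mathcal E=(\mathcal E_z)$ be independent standard exponential variables, indexed by the values of $Z$ and independent of the triple. Let $a$ be the conditional law of $Z$ given $(X,Y)$, and $b$ its conditional law given $X$. Let $W$ minimize $\mathcal E_z/a(z)$. Then $(X,Y,W)$ has the same law as $(X,Y,Z)$, so
\[\rH(W\,|\,\mathcal E)\ge\rI(X,Y\,;W,\mathcal E)\ge\rI(X,Y\,;Z)\ge\rI(X\,;Y)-\delta.\]

Let $J$ be the position of $W$ when the values $z$ are listed in increasing order of $\mathcal E_z/b(z)$. Condition on $(X,Y,W)$. The minimum $\mathcal E_W/a(W)$ is then standard exponential. Given this minimum too, every other $\mathcal E_z$ stochastically dominates a standard exponential, so is at most $c$ with probability at most $c$. Summing over $z$ gives $\E[J\,|\,X,Y,W]\le1+a(W)/b(W)$. Hence
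\[\E\log J\le\E\log\frac{a(W)}{b(W)}+\E\frac{b(W)}{a(W)}\le\delta+1.\]
Comparison with weights proportional to $j^{-2}$ gives $\rH(W\,|\,X,\mathcal E)\le\rH(J)\le2\E\log J+1\le2\delta+3$. The same holds with $Y$ in place of $X$. Now apply~\eqref{eq:id} conditionally on $\mathcal E$, and fix a suitable value of $\mathcal E$.

\step{2}Let $\chi$ be the squared Hellinger distance between the law of $(X,Y)$ and the product of its marginals. We show that $\kappa=O(\chi+\delta)$.

Let $i_{XY},i_{XZ},i_{YZ}$ be the log-likelihood ratios whose means are the three pairwise mutual informations. Let $T$ be the sum of the absolute values of the three log-likelihood ratios whose means are the terms of $\delta$. By the pointwise chain rule, any two of the $i$'s differ by at most $T$. By Lemma~\ref{lem:llr}, $\E[T\,;\,T>1]=O(\delta)$, and so each of the three events $\{i>3\}$ has probability $O(\chi+\delta)$.

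Let $U$ be the indicator of their intersection. A pair of our variables determines that $U=0$ unless its own event occurs, so~\eqref{eq:split} applies with $\eta=O(\chi+\delta)$. By Step 1, the event $\{U=1\}$ contributes $O(\Pr(U=1)+\E\delta_U)=O(\chi+\delta)$ to $\E\kappa_U$. On $\{U=0\}$ we take $W$ to be constant. By Bayes' rule, the contribution is then at most
\[\Pr(U=0)\,\rI(X\,;Y\,|\,U=0)\le\E[i_{XY}\,;\,U=0]+\rH(U|X)+\rH(U|Y).\]
Since $i_{XY}\le3+T$ when $U=0$, the expectation here is at most
\[\E[i_{XY}\,;\,i_{XY}\le3]+4\,\Pr(i_{XY}>3)+\E[T\,;\,T>1]=O(\chi+\delta).\]

\step{3}It remains to find $U$ for which $\eta=O(\delta)$ and $\E\chi_U=O(\delta)$. Regard the three alphabets as disjoint. Let $\nu_x$ and $\nu_z$ be the laws of $Y$ given $X=x$ and given $Z=z$, and let $\nu_y:=\sum_x\Pr(x\,|\,y)\nu_x$. Comparing with the law of $Y$ given $(X,Z)$, we obtain $\E\hel^2(\nu_X,\nu_Z)\le2\delta$. By convexity, $\E\hel^2(\nu_Y,\nu_Z)$ is at most the mean of $\hel^2(\nu_x,\nu_z)$ under $\Pr(y)\Pr(x|y)\Pr(z|y)$, which is $O(\delta)$ by~\eqref{eq:change}. So all three of the mean square distances among $\nu_X,\nu_Y,\nu_Z$ are $O(\delta)$.

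Put $e(\nu):=\sum_y\nu(y)\hel^2(\nu,\nu_y)$. Then $\E e(\nu_X)=\E\hel^2(\nu_X,\nu_Y)=O(\delta)$. By~\eqref{eq:change} we have $e(\nu')\le4e(\nu)+10\hel^2(\nu,\nu')$, so the same bound holds for $\nu_Y$ and $\nu_Z$. If $\hel(\nu,\nu')<1/2$, then $\min\{\nu,\nu'\}$ has mass at least $1/2$. Integrating the triangle inequality through $\nu_y$ against this measure gives
\begin{equation}\label{eq:cluster}
\hel^2(\nu,\nu')\le4e(\nu)+4e(\nu').
\end{equation}
Call one of the measures $\nu_x,\nu_y,\nu_z$ tame if $e\le1/200$. By~\eqref{eq:cluster}, tame measures at distance less than $1/2$ are at distance at most $1/5$. So this relation is an equivalence relation among them. Label each tame measure by its class and every other measure by $*$.

Outside an event of probability $O(\delta)$, the labels of $\nu_X,\nu_Y,\nu_Z$ are all the same. Let $U$ be the majority label, or $*$ if there is none. Two equal labels determine $U$, and two unequal labels leave at most three possibilities. Hence $\eta=O(\delta)$.

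In each class $c$ let $\pi_c$ minimize $e$, and choose $\pi_*$ arbitrarily. If $c(X)$ is the label of $\nu_X$, then~\eqref{eq:cluster} gives $\hel^2(\nu_X,\pi_{c(X)})=O(e(\nu_X))$. So resampling $Y$ from $\pi_{c(X)}$ changes the law of $(c(X),X,Y)$ by $O(\delta)$ in $\hel^2$. Since $\Pr(U\ne c(X))=O(\delta)$, resampling $Y$ from $\pi_U$ changes the law of $(U,X,Y)$ by $O(\delta)$ as well. Finally, the Hellinger distance from a joint law to the product of its marginals is at most twice its distance to any product with the same first marginal. Therefore $\E\chi_U=O(\delta)$, and Step 2 and~\eqref{eq:split} finish the proof.
\end{proof}

\section{Arrays}

\subsection{Definitions and first properties}

\begin{dfn}
An \textbf{array} on a finite $\F$-vector space $E$ is a family $X=(X_v)_{v\in\PP(E)}$ together with one more random variable $\Xi$, its \textbf{background}. We set $X_{\lambda v}:=X_v$ for $\lambda\ne0$, let $X_0$ be constant, and write $X_A:=(X_v)_{v\in A}$. \emph{All entropies of an array are conditioned on its background}, which we often omit from the notation.

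The array has \textbf{level} $t$ and \textbf{error} $k$ \textbf{up to rank} $J$ if
\[|\rH(X_A)-t\rank A|\le k\qquad\hbox{whenever }\rank A\le J.\]
If no rank is mentioned, this is required for all $A$. The \textbf{line defect} is the maximum of $\rH(X_w\,|\,X_u,X_v)$ over all $w\in\spn{u,v}$. The array is \textbf{symmetric} if $\rH(X_{gA})=\rH(X_A)$ for all $A$ and all $g\in\mathrm{GL}(E)$. A \textbf{plane array} is an array on $\F^3$.
\end{dfn}

\begin{lem}\label{lem:local}
\begin{enumerate}
\item[(a)] Suppose that $X$ has line defect at most $k$, and that $|\rH(X_v)-t|\le k$ for all $v\ne0$. If $\rH(X_A)\ge t|A|-k$ for all independent sets $A$ of size at most $J$, then $X$ has level $t$ and error $O_J(k)$ up to rank $J$. If $\dim E=J$, it suffices to assume this lower bound for one basis.
\item[(b)] A plane array has error $O(\Gamma(X))$ at some level. If it has error $k$, then $\Gamma(X)=O(k)$.
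\end{enumerate}
\end{lem}

\begin{proof}
A vector in the span of $J$ others can be reached from them by at most $J$ steps along lines. So the entropy of a set of rank at most $J$ is within $O_J(k)$ of the entropy of any basis of its span. This gives the first assertion of (a). It also transfers the lower bound from one basis of $E$ to every other, and the bound passes to subsets by subadditivity.

For (b), the line defect and the pairwise mutual informations are at most $\Gamma$. If $u,v,w$ are distinct and collinear, then $\rH(X_u)\le\rH(X_u|X_w)+\Gamma\le\rH(X_v)+2\Gamma$. So (a) applies. The converse is immediate from~\eqref{eq:gap}.
\end{proof}

\subsection{A distance between plane arrays}

For plane arrays $(Y,\Xi)$ and $(Y',\Xi')$, let $\dist(Y,Y')$ be the infimum of
\begin{equation}\label{eq:dist}
\rI(\Theta\,;Y\,|\,\Xi)+\rI(\Theta\,;Y'\,|\,\Xi')+\sum_v\rho(Y_v,Y'_v\,|\,\Theta)
\end{equation}
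over all couplings of them with a random variable $\Theta$ that determines both $\Xi$ and $\Xi'$. If $X$ is an array on $E$ and $\iota:\F^3\to E$ is a linear injection, then $X\circ\iota$ is a plane array with the same background.

\begin{lem}\label{lem:dist}
\begin{enumerate}
\item[(a)] The function $\dist$ satisfies the triangle inequality.
\item[(b)] If $X$ has error $k$ on a space of dimension at least $9$, then $\dist(X\circ\iota,X\circ\iota')=O(k)$ for any $\iota$ and $\iota'$. This remains true if $\iota'$ is a function of a random variable independent of $(X,\Xi)$, which is added to the background of $X\circ\iota'$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Take couplings $(Y,\Theta_1,Y')$ and $(Y',\Theta_2,Y'')$, glue them along $(Y',\Xi')$, and put $\Theta:=(\Theta_1,\Theta_2)$. By data processing,
\[\rI(\Theta_2\,;Y\,|\,\Theta_1)\le\rI(\Theta_2\,;Y,\Theta_1\,|\,\Xi')\le\rI(\Theta_2\,;Y'\,|\,\Xi'),\]
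and symmetrically for $Y''$. The Rokhlin distances decrease under conditioning and obey the triangle inequality.

(b) By passing through a third embedding, we may assume that the images of $\iota$ and $\iota'$ are independent. Let $A$ be the image of $\iota-\iota'$, and take $\Theta:=(\Xi,X_A)$. The subspace $A$ is independent of each of the two images, and $\iota v$ and $\iota'v$ agree modulo $A$. So every term of~\eqref{eq:dist} is $O(k)$. For random $\iota'$, argue for each value of the new variable and include that variable in $\Theta$.
\end{proof}

\subsection{Gluing and distillation}

\begin{lem}\label{lem:glue}
For $1\le i\le L$, let $X^i$ be an array on $Q\oplus G_i$ with level $t$ and error $k$ up to rank $J$. Suppose these arrays share their background $\Xi$ and their restriction $X_Q$, and are conditionally independent given $(\Xi,X_Q)$. Regard them together as a partially defined array $X$ on $Q\oplus G_1\oplus\dots\oplus G_L$. If $A=\bigcup_iA_i$, where $A_i\subseteq Q\oplus G_i$ and $\rank(A_i\cup Q)\le J$, then
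\[\rH(X_A)=t\rank A+O(Lk).\]
\end{lem}

\begin{proof}
Let $S_i:=\spn{A_i}$ and $Q_0:=\sum_i(S_i\cap Q)=\spn A\cap Q$. Adjoining first the sets $S_i$ and then $Q_0$ to $A$ adds $O(Lk)$ to its entropy. The resulting entropy lies between
\[\rH(X_{Q_0})+\sum_i\rH(X_{S_i}\,|\,X_Q)\qquad\hbox{and}\qquad\rH(X_{Q_0})+\sum_i\rH(X_{S_i}\,|\,X_{S_i\cap Q}).\]
Both of these equal $t\big(\dim Q_0+\sum_i\dim(S_i/(S_i\cap Q))\big)+O(Lk)=t\rank A+O(Lk)$.
\end{proof}

We often obtain several noisy versions of each point of an array before we obtain the array itself. The next lemma removes that noise.

\begin{lem}[Distillation]\label{lem:distil}
Let $J\ge6$. Suppose that random variables $P_{v,s}$, for $v\in\PP(E)$ and $1\le s\le J$, satisfy
\begin{equation}\label{eq:twins}
\big|\rH\big((P_{v_s,s})_{s\in I}\,\big|\,\Xi\big)-p|I|-t\rank\{v_s:s\in I\}\big|\le k
\end{equation}
for some reals $p,t$, all $I\subseteq\{1,\dots,J\}$ and all choices of the points $v_s$. Then there is an array $W$ on $E$ with background $\Xi$, level $t$ and error $O_J(k)$ up to rank $J$. Moreover $\rH(W_v\,|\,P_{v,s},\Xi)=O(k)$ for all $v$ and $s$.
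\end{lem}

\begin{proof}
For distinct $s,s',s''$, the hypothesis gives $\rI(P_{v,s};P_{v,s'})=t+O(k)$ and $\rI(P_{v,s};P_{v,s'}\,|\,P_{v,s''})=O(k)$. Obtain $W_v$ from $P_{v,1},P_{v,2},P_{v,3}$ by Proposition~\ref{prop:extract}. Then $\rH(W_v)=t+O(k)$. Also $\rH(W_v|P_{v,s})=O(k)$ for $s=1,2$, and hence for all $s$ by~\eqref{eq:two}.

If $v_1,\dots,v_j$ are independent and $j\le J$, then the variables $P_{v_s,s}$ have total correlation $O_J(k)$. By~\eqref{eq:mono}, so do the $W_{v_s}$. If $u,v$ are independent and $w\in\spn{u,v}$, then~\eqref{eq:two} and~\eqref{eq:twins} give
\[\rH(W_u,W_v,W_w)\le\rI(P_{u,1},P_{v,2},P_{w,3}\,;P_{u,4},P_{v,5},P_{w,6})+O(k)=2t+O(k).\]
So the line defect is $O(k)$, and Lemma~\ref{lem:local}(a) applies.
\end{proof}

\subsection{Raising the dimension}

\begin{lem}\label{lem:raise}
An array with level $t$ and error $k$ on a space of dimension $n\ge3$ extends, with the same background, to an array with level $t$ and error $O_n(k)$ on a space of dimension $n+1$.
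\end{lem}

\begin{proof}
In this proof constants may depend on $n$. We say that one variable nearly determines another if the conditional entropy is $O(k)$, and a line means a two-dimensional subspace.

Glue two copies of the array, on spaces $E_1$ and $E_2$, along a common hyperplane $Q$. Let $E:=E_1+E_2$, and call the points of $E_1\cup E_2$ old. By Lemma~\ref{lem:glue}, any set $A$ of old points has entropy $t\rank A+O(k)$.

\step{1}Let $w=v_1+v_2$ be a new point, with $v_i\in E_i\setminus Q$. The lines through $w$ that meet $Q$ trivially are $\spn{v_1+z,v_2-z}$ for $z\in Q$. Put $P_z:=(X_{v_1+z},X_{v_2-z})$. For affinely independent $z,z',z''$, two of the corresponding lines span three dimensions and all three span four. Hence
\[\rI(P_z;P_{z'})=t+O(k)\qquad\hbox{and}\qquad\rI(P_z;P_{z'}\,|\,P_{z''})=O(k).\]
Since $\dim Q\ge2$, we can fix such a triple $z_1,z_2,z_3$. Proposition~\ref{prop:extract} gives a variable $X_w$ of entropy $t+O(k)$ that is nearly determined by each of $P_{z_1}$ and $P_{z_2}$. By~\eqref{eq:two}, it is nearly determined by $P_z$ for every $z$ off the affine line through $z_1$ and $z_2$. This includes $z_3$, and repeating the argument with $z_1$ and $z_3$ covers every remaining $z$.

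\step{2}Any two distinct points $w,w'$ are nearly determined by sets of old points with independent spans. Indeed, if $w$ is new, choose one of the above lines $\ell$ through $w$ that avoids $w'$. If $w'$ is also new, then the corresponding lines through $w'$ span $E$, so one of them leaves $\ell+\spn{w'}$ and therefore meets $\ell$ trivially. It follows that $\rH(X_w,X_{w'})\ge2t-O(k)$.

\step{3}Every line $\ell$ has $\rH(X_\ell)\le2t+O(k)$. This is clear if all its points are old, and it follows from Step 1 if $\ell\cap Q=0$. Otherwise $\ell=\spn{w,z_0}$ with $w$ new and $z_0\in Q$. Then $X_\ell$ is nearly determined by $(P_z,X_{z_0})$ for every $z\in Q$. If $z\notin\spn{z_0}$, then $(P_0,X_{z_0})$ and $(P_z,X_{z_0})$ have mutual information $2t+O(k)$, so~\eqref{eq:two} gives the bound.

Steps 2 and 3 show that the line defect is $O(k)$. Apply Lemma~\ref{lem:local}(a) with a basis of old points.
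\end{proof}

\bigskip
\noindent{\bf\large Part II: Structure of arrays with a small gap}

\section{The case of equality}

The following is a coordinatization argument in the manner of~\cite{Mat}. We include it for completeness.

\begin{prop}\label{prop:exact}
Let $(Y_v)_{v\in\PP(\F^3)}$ be countably-valued. Suppose that non-collinear triples are independent, and that in a collinear triple any two variables determine the third. Then there is a uniformly random linear map $\Lambda$ from $\F^3$ to a finite vector space $V$ such that $Y_v$ and $\Lambda(v)$ determine each other for every $v$.
\end{prop}

\begin{proof}
Discard values of probability zero. For distinct collinear $u,v,w$, the pairs $(Y_u,Y_v)$ and $(Y_u,Y_w)$ determine each other, and all pairs of variables are independent. So $\Pr(Y_v=a)=\Pr(Y_w=b)$ for all $a$ and $b$. Thus all the variables are uniform on finite sets of the same size, and any non-collinear triple is a system of coordinates.

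Use the coordinates $(x,y,z):=(Y_{e_1},Y_{e_2},Y_{e_3})$, and name one value of each $0$. Label the values of $Y_{(1,\lambda,\mu)}$ so that it equals $x$ when $y=z=0$. Write $x\circ_\lambda y:=Y_{(1,\lambda,0)}$ and $x\bullet_\mu z:=Y_{(1,0,\mu)}$. Identify the three alphabets with one set $V$ so that $0\circ_1y=y$ and $0\bullet_1z=z$. Since $Y_{(1,\lambda,\mu)}$ is a function of $(x\circ_\lambda y,z)$, and also of $(x\bullet_\mu z,y)$, we obtain
\begin{equation}\label{eq:coord}
Y_{(1,\lambda,\mu)}=(x\circ_\lambda y)\bullet_\mu z=(x\bullet_\mu z)\circ_\lambda y.
\end{equation}
For $(\lambda,\mu)\ne(0,0)$, the variable $Y_{(0,\lambda,\mu)}$ is equivalent to the value of~\eqref{eq:coord} at $(0,y,z)$. Together with $x$, it determines $Y_{(1,\lambda,\mu)}$.

Write $+$ for $\circ_1$. Taking $\lambda=\mu=1$ and $x=0$ gives $y\bullet_1z=z+y$. Then~\eqref{eq:coord} says that $+$ is associative, so $(V,+)$ is a group. Since $Y_{(1,1,1)}=z+x+y$ is a function of $(x,z+y)$, it equals $x+z+y$, and the group is abelian. Put $\alpha_\lambda(y):=0\circ_\lambda y$ and $\beta_\mu(z):=0\bullet_\mu z$. Setting $x=0$ in~\eqref{eq:coord}, once with $\mu=1$ and once with $\lambda=1$, we deduce that
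\[Y_{(1,\lambda,\mu)}=x+\alpha_\lambda(y)+\beta_\mu(z).\]
For $\lambda\ne0$, the vectors $(0,\lambda,\lambda\mu)$ and $(0,1,\mu)$ give the same point. Hence $\alpha_\lambda(y)+\beta_{\lambda\mu}(z)=\alpha_\lambda(y+\beta_\mu(z))$. It follows that $\alpha_\lambda=\beta_\lambda$, that this map is additive, and that $\alpha_{\lambda\mu}=\alpha_\lambda\alpha_\mu$. Finally, $Y_{(1,\lambda+\mu,\mu)}$ is a function of $(x+\alpha_\lambda(y),y+z)$, which forces $\alpha_{\lambda+\mu}=\alpha_\lambda+\alpha_\mu$. So $V$ is an $\F$-vector space, and we take $\Lambda(a,b,c):=ax+by+cz$.
\end{proof}

\begin{cor}\label{cor:compact}
For all $b,\alpha>0$ there is $\gamma>0$ for which the following holds. Let $Y$ be a plane array with constant background, $\Gamma(Y)\le\gamma$, and $\rH(Y_v)\le b$ for all $v$. Then $Y$ can be coupled with a uniformly random linear map $\Lambda:\F^3\to V$, where $\log|V|\le b$, so that for some injections $f_v$ we have
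\[\Pr\big(Y_v=f_v(\Lambda(v))\ \hbox{for all }v\big)\ge1-\alpha.\]
\end{cor}

\begin{proof}
Suppose not, and take counterexamples with $\Gamma\to0$. Label the values of each $Y_v$ by positive integers in decreasing order of probability. Then $\E\log Y_v\le\rH(Y_v)\le b$, so a subsequence of the joint laws converges in total variation. Entropy, conditional entropy and total correlation are lower semicontinuous. So Proposition~\ref{prop:exact} applies to the limit and gives $\log|V|\le b$, a contradiction.
\end{proof}

\section{Reducing the error}

From now on we fix $L:=128$ and $R:=6L$.

\begin{lem}[Lupanov's bound]\label{lem:circuit}
Let $A$ and $A'$ be bases of a space of dimension $n\ge2$. Starting from $A$, one can produce all of $A'$ in $O(n^2/\log n)$ steps, each of which adds one vector in the span of two earlier vectors.
\end{lem}

\begin{proof}
Divide $A$ into $O(n/\log n)$ blocks of size at most $\lceil\frac12\log_qn\rceil$. List the whole span of each block, using $O(\sqrt n)$ steps per block. Each member of $A'$ is a sum of one listed vector from each block.
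\end{proof}

The next proposition is the heart of the paper. It starts from an array with excellent independence but only a moderate line defect, and makes both errors small.

\begin{prop}\label{prop:improve}
For every $\eps>0$ there is an integer $r$ for which the following holds. Let $(X,\Xi)$ be a symmetric array on $G\oplus D$, where $\dim D=r$. Suppose that $\rH(X_v)=t$ for $v\ne0$, that the line defect is at most $k$, and that
\begin{equation}\label{eq:indep}
\rI(X_w\,;X_A)\le k/r\qquad\hbox{whenever }\rank A\le r\hbox{ and }w\notin\spn A.
\end{equation}
Then there are a set $S\subseteq D$ and an array $W$ on $G$ with background $(\Xi,X_S)$ such that
\begin{enumerate}
\item[(a)] $W$ has error $\eps k$ up to rank $R$, at a level $t'$ with $|t'-t|\le rk$, and
\item[(b)] $\rho(W_v,X_v\,|\,\Xi,X_S)\le rk$ for every $v\in G$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose not, and take a counterexample for each $r\ge R$. In each of them $k>0$, since otherwise $W=X$ would do.

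\step{1}\emph{A limiting entropy function.} Let $A$ be a finite subset of an $\F$-vector space of countably infinite dimension. For large $r$, embed its span in the space of the $r$th counterexample and put
\[h_r(A):=\big(\rH(X_A)-t\rank A\big)/k.\]
By symmetry this does not depend on the embedding. For fixed $A$ it is bounded in $r$, from above by the line defect and from below by~\eqref{eq:indep}. Pass to a subsequence along which $h_r$ converges pointwise to a function $h$. Write $h(C\,|\,A):=h(C\cup A)-h(A)$. Then:
\begin{enumerate}
\item[(h1)] $h$ is invariant under injective linear maps;
\item[(h2)] $h(w\,|\,A)\ge0$, with equality if $w\notin\spn A$, and $h(w\,|\,u,v)\le1$ if $w\in\spn{u,v}$;
\item[(h3)] if $A\subseteq A'$, and $C$ adds the same rank to $A$ as it does to $A'$, then $h(C\,|\,A')\le h(C\,|\,A)$.
\end{enumerate}

\step{2}\emph{Thickening the points.} Let $M$ be a large multiple of $4R$. Choose vectors $e_1,\dots,e_M$, $b_1,\dots,b_M$, a subspace $G_*$ of dimension $R$, and a chain of subspaces $U_0\subset U_1\subset\cdots$ with $\dim U_j=j$. Take the $2M$ vectors, $G_*$ and $\bigcup_jU_j$ to be jointly independent. Put
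\[\Delta:=\spn{e_1,\dots,e_M},\qquad B':=\{b_s\},\qquad B'':=\{b_s+e_s\},\qquad B:=B'\cup B'',\qquad E_*:=\spn B\oplus G_*.\]
One may think of $X_B$ as a noisy observation of each $X_{e_s}$, made along its own line. For $A\subseteq E_*$ let
\[A^i:=U_i\cup\bigcup_{a\in A}(\F a+U_i),\]
and abbreviate $\{w\}^i$ to $w^i$. By (h2) and (h3), the limit $\Phi(A):=\lim_ih(B\,|\,A^i)$ exists, and
\begin{equation}\label{eq:sandwich}
0\le\Phi(A)\le h(B\,|\,A^i\cup U_j)\le h(B\,|\,A^i)\qquad(j\ge i).
\end{equation}

For non-zero $w\in E_*$, the sequence $h(w^i\,|\,U_j)$ decreases, once $j\ge i$, to a limit $p_i$ that does not depend on $w$. More generally, if $C\subseteq E_*\oplus U_i$ and $w\notin\spn C+U_i$, then
\begin{equation}\label{eq:free}
h(w^i\,|\,C\cup U_j)\to p_i\qquad\hbox{as }j\to\infty.
\end{equation}
Indeed, this quantity is at most $h(w^i|U_j)$. On the other hand, some injective linear map fixes $w$ and $U_j$ and sends $C$ into a later $U_{j'}$. So it is at least $h(w^i|U_{j'})\ge p_i$, by (h1) and (h3).

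We repeatedly use the identity
\begin{equation}\label{eq:swap}
h(B\,|\,C)-h(B\,|\,C\cup w^i)=h(w^i\,|\,C)-h(w^i\,|\,C\cup B).
\end{equation}
Take $C=A^i\cup U_j$, and let $j$ and then $i$ tend to infinity. By~\eqref{eq:sandwich} and~\eqref{eq:free},
\begin{equation}\label{eq:drop}
\Phi(A\cup\{w\})=\Phi(A)\qquad\hbox{if }w\notin\spn{A\cup B}.
\end{equation}

\step{3}\emph{On independent subsets of $\Delta\oplus G_*$, the value of $\Phi$ depends only on the span.} Let $A$ be such a set, let $a,b\in A$ be distinct, and let $w=a+\lambda b$ with $\lambda\ne0$. We show that $\Phi(A\cup\{w\})=\Phi(A)$. The inequality `$\le$' follows from (h3).

Fix $j\ge i$. The span of $A$ meets each of $\spn{B'}$ and $\spn{B''}$ trivially. So there are linear functionals $\lambda_1,\lambda_2$ on $E_*\oplus U_j$ such that
\begin{itemize}
\item $\lambda_1(a)=1$, and $\lambda_1$ vanishes on $A\setminus\{a\}$, $B'$ and $U_j$;
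\item $\lambda_2(b)=1$, and $\lambda_2$ vanishes on $A\setminus\{b\}$, $B''$ and $U_j$.
\end{itemize}
Every member of $A^j\cup B$ is annihilated by at least one of them. Choose an injective linear map that fixes $a$, $b$ and $U_j$, and sends $\ker\lambda_1\cap\ker\lambda_2$ into some later $U_{j'}$. This map fixes $w^i$ and sends $A^j\cup B$ into $\{a,b\}^{j'}$. Therefore
\[h(w^i\,|\,\{a,b\}^{j'})\le h(w^i\,|\,A^j\cup B)\le h(w^i\,|\,A^j)\le h(w^i\,|\,\{a,b\}^j).\]
The sequence on the right is decreasing and non-negative, so both ends tend to the same limit as $j\to\infty$. By~\eqref{eq:swap} and (h3), it follows that
\[\Phi(A)=\lim_jh(B\,|\,A^j\cup w^i)\le h\big(B\,\big|\,(A\cup\{w\})^i\big).\]
Letting $i\to\infty$ gives the inequality `$\ge$'.

The same reasoning applies to the independent set obtained from $A$ on replacing $a$ by $w$. So this replacement preserves $\Phi$. Such replacements and rescalings connect any two bases of a subspace. We may therefore define $\Psi(V):=\Phi(A)$ for any subspace $V\le\Delta\oplus G_*$ and any basis $A$ of it. By~\eqref{eq:drop},
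\begin{equation}\label{eq:meet}
\Psi(V)=\Psi(V\cap\Delta).
\end{equation}

\step{4}\emph{An interval on which $\Psi$ is nearly linear.} Let $V\le\Delta$ have basis $A$, and let $a,b\in\Delta$ be independent modulo $V$. We claim that
\begin{equation}\label{eq:defect}
\Psi(V+\spn a)+\Psi(V+\spn b)-\Psi(V)-\Psi(V+\spn{a,b})\ge0.
\end{equation}
Put $C=A^i\cup U_j$. By two uses of~\eqref{eq:swap}, the left-hand side is the limit, in $j$ and then $i$, of
\[\big[h(a^i\,|\,C\cup B)-h(a^i\,|\,C\cup B\cup b^i)\big]-\big[h(a^i\,|\,C)-h(a^i\,|\,C\cup b^i)\big].\]
The first bracket is non-negative by (h3), because $a\in\spn B$. The second tends to zero by~\eqref{eq:free}. This proves the claim.

Next, extend $A$ to a basis $A'$ of $\spn B$. By (h2), (h3) and Lemma~\ref{lem:circuit},
\begin{equation}\label{eq:small}
0\le\Psi(V)\le h(B\,|\,A)\le h(A'\,|\,A)+h(B\,|\,A')=h(B\,|\,A')=O(M^2/\log M).
\end{equation}

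Let $\psi(m)$ be the average of $\Psi$ over the $m$-dimensional subspaces of $\Delta$. The average of~\eqref{eq:defect} over all choices with $\dim V=m$ is $c_m:=2\psi(m+1)-\psi(m)-\psi(m+2)$, so $\psi$ is concave. By~\eqref{eq:small}, its slopes at $M/4$ and $3M/4$ are $O(M/\log M)$ in absolute value. So the $c_m$ between these points sum to $O(M/\log M)$, and there is an $m$ for which
\[c_m+\dots+c_{m+R-1}=O(1/\log M).\]
Choose $V\le V'\le\Delta$ uniformly at random with dimensions $m$ and $m+R$. The expression~\eqref{eq:defect} has only boundedly many instances involving subspaces between $V$ and $V'$, and each is non-negative. So we can fix $V$ and $V'$ for which all those instances are $O(1/\log M)$.

By telescoping, the increment of $\Psi$ on adding a new vector $a\in V'$ to any intermediate subspace is $\Psi(V+\spn a)-\Psi(V)+O(1/\log M)$. If $a$ and $b$ are independent modulo $V$, then adding either of them to $V+\spn{a+b}$ gives the same subspace. So this increment is nearly independent of $a$ as well. Thus, for some real $\sigma$,
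\begin{equation}\label{eq:linear}
\Psi(V'')=\Psi(V)+\sigma(\dim V''-m)+O(1/\log M)\qquad(V\le V''\le V').
\end{equation}

\step{5}\emph{Construction of $W$.} Let $A_0$ be a basis of $V$, and let $a_1,\dots,a_R$ complete it to a basis of $V'$. Given $I\subseteq\{1,\dots,R\}$ and non-zero vectors $v_s\in G_*$ for $s\in I$, let
\[A:=A_0\cup\{v_s+a_s:s\in I\},\qquad n:=\rank\{v_s:s\in I\}.\]
The set $A$ is independent. The subspace $\spn A\cap\Delta$ lies between $V$ and $V'$ and has dimension $m+|I|-n$. So~\eqref{eq:meet} and~\eqref{eq:linear} give $\Phi(A)-\Phi(A_0)=\sigma(|I|-n)+O(1/\log M)$.

Put $S:=B\cup A_0^i\cup U_j$. Then
\[h(A^i\,|\,S)=h(A^i\,|\,A_0^i\cup U_j)+h(B\,|\,A^i\cup U_j)-h(B\,|\,A_0^i\cup U_j).\]
There are only finitely many choices of $A$. By~\eqref{eq:sandwich} and~\eqref{eq:free}, we may fix $i$ and then $j$ so large that, for all of them,
\begin{equation}\label{eq:goal}
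h(A^i\,|\,S)=(p_i+\sigma)|I|-\sigma n+O(1/\log M).
\end{equation}

Now return to the $r$th counterexample, with $r$ large and in our subsequence. Embed $\spn B\oplus U_j$ in $D$. For $v\in\PP(G)$ and $s\le R$, let $P_{v,s}$ be the restriction of $X$ to $(v+a_s)^i$. Any $R$ vectors of $G$ have the same linear relations as some $R$ vectors of $G_*$, and $A^i$ adds rank $n$ to $S$. So~\eqref{eq:goal} gives
\[\rH\big((P_{v_s,s})_{s\in I}\,\big|\,\Xi,X_S\big)=k(p_i+\sigma)|I|+(t-\sigma k)\,n+O(k/\log M).\]
Lemma~\ref{lem:distil} now provides an array $W$ with background $(\Xi,X_S)$, level $t':=t-\sigma k$, and error $O(k/\log M)$ up to rank $R$. This error is at most $\eps k$ if $M$ was chosen large enough.

Finally, $(v+a_1)^i$ lies in the span of $v$ and $S$. Hence $\rH(P_{v,1}\,|\,X_v,X_S)$, and with it $\rH(W_v\,|\,X_v,X_S)$, is at most $C_0k$ for some $C_0$ independent of $r$. Since $\rH(X_v\,|\,X_S)\le t$ and $\rH(W_v\,|\,X_S)\ge t'-\eps k$, we also have $\rH(X_v\,|\,W_v,X_S)\le(C_0+|\sigma|+\eps)k$. So (a) and (b) hold once $r$ is large, a contradiction.
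\end{proof}

\section{The gap and mixtures of linear codes}

\subsection{Halving the error in a fixed dimension}

To iterate Proposition~\ref{prop:improve}, we must restore both its independence hypothesis and the dimensions that it consumes. The following weak form of independence can be maintained. Let $d$ be a multiple of $L$, and put $\eta:=(\log d)^{-1/2}$.

\begin{dfn}
An array on a $d$-dimensional space is \textbf{$k$-regular} if, for some $t$, its line defect is at most $k$, every point has $|\rH(X_v)-t|\le k$, and some basis has entropy at least $dt-\eta d^2k$.
\end{dfn}

By Lemma~\ref{lem:local}(a), a $k$-regular array has error $O_d(k)$.

\begin{prop}\label{prop:halve}
There is a dimension $d$, depending only on $q$, with the following property. For every $k$-regular array $X$ on $\F^d$ and every linear injection $\iota:\F^3\to\F^d$, there are a $(k/2)$-regular array $X^*$ on $\F^d$ and a linear injection $\iota^*$ such that $\dist(X\circ\iota,X^*\circ\iota^*)=O(k)$.
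\end{prop}

\begin{proof}
We choose a small constant $\eps$ in Step 4, independently of $d$. Then we take $r$ from Proposition~\ref{prop:improve}, and finally let $d$ be large in terms of $r$. Until Step 5, implied constants do not depend on $d$.

\step{1}\emph{Symmetrization.} Let $g$ be an independent uniform element of $\mathrm{GL}(\F^d)$. Define $\widetilde X_v:=X_{gv}$, with $g$ added to the background. This array is symmetric and has line defect at most $k$. By Lemma~\ref{lem:circuit}, the entropies of any two bases in $X$ differ by $O(kd^2/\log d)$. Therefore the decreasing sequence
\[u_j:=\rH(\widetilde X_{e_{j+1}}\,|\,\widetilde X_{e_1},\dots,\widetilde X_{e_j})\qquad(0\le j<d)\]
satisfies
\[\sum_j(u_0-u_j)\le dk+\eta d^2k+O(kd^2/\log d)\le2\eta d^2k.\]
Hence $u_0-u_{3d/4}\le8\eta dk$. Put $n:=d/64$, and divide $[0,3d/4]$ into $24$ intervals of length $2n$. For one of them,
\begin{equation}\label{eq:flat}
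u_m-u_{m+2n}\le\eta dk/3.
\end{equation}

\step{2}\emph{Conditioning.} Let $A$ be an $r$-dimensional subspace independent of $e_1,\dots,e_{m+n}$, and put $f(j):=\rH(\widetilde X_A\,|\,\widetilde X_{e_1},\dots,\widetilde X_{e_j})$. Then $f(m)\le ru_m+O_r(k)$ and $f(m+n)\ge ru_{m+2n}$. By~\eqref{eq:flat}, some $j\in[m,m+n)$ satisfies
\[\rI(\widetilde X_A\,;\widetilde X_{e_{j+1}}\,|\,\widetilde X_{e_1},\dots,\widetilde X_{e_j})=f(j)-f(j+1)=O_r(\eta k)\le k/r.\]
Let $X'$ be the restriction of $\widetilde X$ to $E':=\spn{e_{j+1},\dots,e_{j+n}}$, with $\widetilde X_{e_1},\dots,\widetilde X_{e_j}$ added to the background. It is symmetric, has line defect at most $k$, and satisfies~\eqref{eq:indep}. Its points have entropy $t_1:=u_j$. By~\eqref{eq:flat}, every independent set $A\subseteq E'$ has
\begin{equation}\label{eq:basis}
\rH(X'_A)\ge|A|(t_1-\eta dk/3).
\end{equation}

\step{3}\emph{Reduction of the error.} Choose independent subspaces $G_1,Q,D$ of $E'$, with dimensions $d/L$, $6(L-1)$ and $r$. Apply Proposition~\ref{prop:improve} to $X'$ with $G:=G_1\oplus Q$. We obtain $S\subseteq D$ and an array $W$ with error $\eps k$ up to rank $R$, at a level $t_2$ with $|t_2-t_1|\le rk$.

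Let $A_1$ be a basis of $G_1$. Use part (b) of that proposition, and then~\eqref{eq:basis} for a basis of $G\oplus D$. This gives
\begin{equation}\label{eq:Wbasis}
\rH(W_{A_1}\,|\,W_Q)\ge\rH(X'_{A_1}\,|\,X'_{Q\oplus D})-O_r(dk)\ge\frac dL\Big(t_2-\frac{\eta dk}3\Big)-O_r(dk).
\end{equation}

\step{4}\emph{Restoring the dimension.} Glue $L$ copies $W^1,\dots,W^L$ of $W$ along $W_Q$ and the background. Say that $W^i$ lives on $Q\oplus G_i$, and let $E^*:=G_1\oplus\dots\oplus G_L$, which has dimension $d$. Write $Q$ as a direct sum of six subspaces of dimension $L-1$. In the $s$th of these, choose spanning vectors $z_{s,1},\dots,z_{s,L}$ whose sum is zero. For $v=v_1+\dots+v_L\in\PP(E^*)$, with $v_i\in G_i$, put
\[P_{v,s}:=\big(W^i_{v_i+z_{s,i}}\big)_{i=1}^L\qquad(1\le s\le6).\]
The $L$ vectors appearing here sum to $v$. Their span is also spanned by $v$ and the first $L-1$ of them. Those $L-1$ vectors, taken over all $s$, are independent modulo $E^*$. Since $R=6+\dim Q$, Lemma~\ref{lem:glue} shows that~\eqref{eq:twins} holds with $J=6$, $p=(L-1)t_2$, level $t_2$, and error $O(\eps k)$.

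Lemma~\ref{lem:distil} gives an array $X^*$ on $E^*$ with level $t_2$ and error $O(\eps k)$ up to rank $6$. We choose $\eps$ so that its line defect and all the values $|\rH(X^*_v)-t_2|$ are at most $k/2$.

If $v\in G_i$, then $\rI(P_{v,1};P_{v,2}\,|\,W^i_v)=O(\eps k)$ by Lemma~\ref{lem:glue}. So $\rH(X^*_v\,|\,W^i_v)=O(\eps k)$ by~\eqref{eq:two}. Both variables have entropy $t_2+O(\eps k)$, and hence
\begin{equation}\label{eq:close}
\rho(X^*_v,W^i_v)=O(\eps k)\qquad(v\in G_i).
\end{equation}
The $L$ copies of $A_1$ form a basis of $E^*$. By~\eqref{eq:close}, conditional independence and~\eqref{eq:Wbasis}, its entropy in $X^*$ is at least
\[dt_2-\eta d^2k/3-O_r(dk)\ge dt_2-\eta d^2k/2.\]
Thus $X^*$ is $(k/2)$-regular.

\step{5}\emph{The distance moved.} Now $d$ is fixed in terms of $q$, so $X$ and $\widetilde X$ have error $O(k)$. Let $\iota^*$ be any linear injection of $\F^3$ into $G_1$. By Lemma~\ref{lem:dist}(b), $\dist(X\circ\iota,\widetilde X\circ\iota^*)=O(k)$. The background of $W$ is obtained from that of $\widetilde X$ by adding the values of $\widetilde X$ on a subset of $\spn{e_1,\dots,e_j}\oplus D$. That subspace is independent of $G_1$, so these values have mutual information $O(k)$ with $\widetilde X\circ\iota^*$. Take $\Theta$ to be the background of $W$. Then Proposition~\ref{prop:improve}(b) and~\eqref{eq:close} give $\dist(\widetilde X\circ\iota^*,X^*\circ\iota^*)=O(k)$.
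\end{proof}

\subsection{Proof of Theorem A}

\begin{proof}[Proof of Theorem A]
We begin with the converse. Suppose that the quantities in (a)--(c) are at most $k$. For any set $A$ of points, (a) and (b) give $\rH(X_A)=\rH(\Lambda|_A\,|\,\Theta)+O(k)$. By (c) and data processing for divergence, this equals $\rank A\cdot\E\log|V_\Theta|+O(k)$. So $\Gamma(X)=O(k)$ by Lemma~\ref{lem:local}(b).

For the main assertion, write $\Gamma:=\Gamma(X)$. By Proposition~\ref{prop:exact}, we may assume that $\Gamma>0$. Give $X$ a constant background. Lemmas~\ref{lem:local}(b) and~\ref{lem:raise} extend it to an $O(\Gamma)$-regular array on $\F^d$. Apply Proposition~\ref{prop:halve} repeatedly, and sum the distances using Lemma~\ref{lem:dist}(a). This produces plane arrays $(Y,\Xi)$ with $\Gamma(Y)$ arbitrarily small, each having a coupling with $X$ and a variable $\Theta$ such that $\Theta$ determines $\Xi$ and
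\begin{equation}\label{eq:near}
\rI(\Theta\,;X)+\rI(\Theta\,;Y\,|\,\Xi)+\sum_v\rho(X_v,Y_v\,|\,\Theta)=O(\Gamma).
\end{equation}
In particular, $\rH(Y_v\,|\,\Xi)\le\rH(X_v)+O(\Gamma)$ uniformly over these arrays.

It remains to replace $Y$ by a linear map. Choose a large $b$, then a small $\alpha$, and let $\gamma$ be given by Corollary~\ref{cor:compact}. Call a value $\xi$ of $\Xi$ good if that corollary applies to the conditional law of $Y$ given $\Xi=\xi$. By Markov's inequality, we can make the probability of a bad value as small as we wish, by taking $b$ large and then $\Gamma(Y)$ small compared with $\gamma$.

For good $\xi$, take $V_\xi$ and $\Lambda$ from the corollary. For bad $\xi$, take $V_\xi=0$. Glue $\Lambda$ to $(X,\Theta)$ along $(Y,\Xi)$. Since $\Lambda$ is uniform given $\Xi$,
\[3\,\E\log|V_\Xi|-\rH(\Lambda\,|\,\Theta)=\rI(\Theta\,;\Lambda\,|\,\Xi)\le\rI(\Theta\,;Y\,|\,\Xi).\]
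So (a) and (c) follow from~\eqref{eq:near}.

By Fano's inequality, $\rH(\Lambda(v)\,|\,Y_v,\Xi)\le\rH(\alpha,1-\alpha)+\alpha b$. Hence $\rH(\Lambda(v)\,|\,X_v,\Theta)$ exceeds $\rH(Y_v\,|\,X_v,\Theta)$ by at most this amount. In the other direction, $Y_v$ is a function of $(\Lambda(v),\Xi)$ outside an event of probability $\beta\le\alpha+\Pr(\Xi\hbox{ is bad})$. If $K_v$ is the alphabet of $X_v$, it follows that
\[\rH(X_v\,|\,\Lambda(v),\Theta)\le\rH(X_v\,|\,Y_v,\Theta)+\rH(\beta,1-\beta)+\beta\log|K_v|.\]
The alphabets $K_v$ are fixed throughout. So both additional errors can be made smaller than $\Gamma$, and (b) follows from~\eqref{eq:near}.
\end{proof}

\subsection{Proof of Theorem B}

\begin{proof}[Proof of Theorem B]
Let $X=(X_v)$ be a uniformly random isomorphism from $\PP(\F^3)$ onto one of the subplanes. Then $\rH(X)\ge3\log N-\log K$. The images of two points determine the image of any collinear point up to $O(1)$ choices. So the images of three non-collinear points determine $X$ up to $O(1)$ choices. Since $\rH(X_v)\le\log N$, it follows that $\Gamma(X)=O(\log K)$.

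Apply Theorem A. For every $\theta$ we have $\rH(X\,|\,\Theta=\theta)\le3\log N+O(1)$, and the integrands in (b) and (c) are non-negative. So by Markov's inequality we can condition on a single value of $\Theta$ for which
\[\rH(X)\ge3\log N-O(\log K),\qquad\sum_v\rho(X_v,\Lambda(v))=O(\log K),\qquad3\log|V|\le\rH(\Lambda)+O(\log K).\]
These bounds also give $|V|\le K^{O(1)}N$.

Make the following random choices independently. For each $v$ and each point $x$ of the system, draw $f_v(x)\in V$ from the law of $\Lambda(v)$ given $X_v=x$. For each $v$ and $y\in V$, draw a point $g_v(y)$ from the law of $X_v$ given $\Lambda(v)=y$. Where these laws are undefined, choose arbitrarily. Finally, give each point $x$ a uniform colour $c(x)\in\PP(\F^3)$.

Keep a point $x$ of colour $v$ if $g_v(f_v(x))=x$, and send it to the projective point of $V\oplus\F^3$ spanned by $(f_v(x),v)$. This map is injective on the points that are kept. Call an isomorphism $(x_v)$ onto a subplane successful if there is a linear map $\lambda:\F^3\to V$ such that
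\[c(x_v)=v,\qquad f_v(x_v)=\lambda(v),\qquad g_v(\lambda(v))=x_v\qquad\hbox{for all }v.\]
In that case all its points are kept, and its blocks are mapped onto the lines in the graph of $\lambda$.

For a given $(x_v)$, different maps $\lambda$ give disjoint events. Write $p$ for probabilities under the joint law of $(X,\Lambda)$. The expected number of successful isomorphisms is at least a positive constant times
\begin{align*}
\sum_{x,\lambda}\prod_vp(\lambda(v)\,|\,x_v)\,p(x_v\,|\,\lambda(v))&\ge\E\,\frac{\prod_vp(\Lambda(v)\,|\,X_v)\,p(X_v\,|\,\Lambda(v))}{p(X,\Lambda)}\\
&\ge\exp\Big(\rH(X,\Lambda)-\sum_v\rho(X_v,\Lambda(v))\Big)\ge\frac{N^3}{K^{O(1)}},
\end{align*}
by Jensen's inequality. Each subplane accounts for $O(1)$ isomorphisms, so some outcome of the random choices proves the theorem.
\end{proof}

\section{Directions for further research}

\subsection{Constants and dimensions}

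Our proof of Proposition~\ref{prop:improve} uses compactness, and so gives no explicit value for the constant in Theorem A.

\begin{ques}
Can the constant be taken polynomial in $q$?
\end{ques}

The theorem of~\cite{Aus} concerns a growing number of variables and an error averaged over them. This suggests another version of our problem.

\begin{ques}
Suppose that an array on $\F^n$ has small $\Gamma$ on average over its planes. Is it close, on average over its points, to a mixture of random linear maps, with a constant independent of $n$?
\end{ques}

\subsection{Other configurations}

The finiteness of $\F$ is essential to the averaging in Step 4 of Proposition~\ref{prop:improve}, and Green's example shows that associativity alone is not enough for exact agreement with a group. This leaves an intermediate case.

\begin{ques}
Consider a configuration whose exact representations are the abelian groups, with no restriction on the exponent. Is a distribution with a small gap close to a mixture of configurations in abelian groups, with a linear loss?
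\end{ques}

\begin{ques}
Which $\F$-representable matroids have a gap that is equivalent, as in Theorem A, to the distance from mixtures of their linear representations?
\end{ques}

\end{document}
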